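\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Dcal{\mathcal{D}}
\def\Hcal{\mathcal{H}}
\def\Wcal{\mathcal{W}}
\def\la{\lambda}
\def\s{\sigma}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\begin{document}
\title[Irreducibility of the spectral curve]{Anharmonic oscillators and Jacobi pencils: irreducibility of the spectral curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the analytic continuation in $z$ of the eigenvalues of the pencil $-d^2/dx^2+V+zW$. For arbitrary real polynomials $V$, $W$ on the half-line, with $V$ confining and $\deg V>\deg W\ge1$, we prove that the spectral curve is irreducible: the perturbation series of any one eigenvalue determines all the others. The phenomenon discovered by Bender and Wu, and proved by Eremenko and Gabrielov for the quartic oscillator, thus occurs for every even anharmonic oscillator and for radial oscillators in any dimension. The same holds on a finite interval for analytic $V$ and monotone analytic $W$, which covers the infinite Jacobi matrices of the Mathieu, spheroidal and Stark problems.

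The proof finds a region of large $z$ in which the curve is given exactly by the equation $e^u(1+e^v)=1$ in suitable coordinates. It also bounds the radii of convergence of the perturbation series and shows that none of these series is holonomic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}
\noindent
The eigenvalues of a finite matrix $A+zB$ are algebraic functions of the coupling constant $z$. For Jacobi matrices, Kuznetsov and Sklyanin \cite{KS} expanded them in explicit hypergeometric series and left open the question of where the series converge. Convergence is destroyed by branch points, at which eigenvalues are permuted. Behind that question there is therefore a global one, which keeps its meaning for infinite matrices and differential operators: which eigenvalues can be reached from a given one by analytic continuation?

In 1969 Bender and Wu \cite{BW} argued, from a formal WKB analysis and numerical work, that all the even levels of the quartic oscillator are branches of a single function, and that the same is true of the odd levels. Simon \cite{Sim} laid the rigorous foundations of the subject, and the statement itself was proved forty years after \cite{BW} by Eremenko and Gabrielov \cite{EG1}. Their method rests on Nevanlinna's parametrisation of Schr\"odinger equations by Stokes data. It applies to a few other special families \cite{EG2}, and in higher degree to families in which all the coefficients of the potential vary \cite{AG,Al}. It does not control a given line inside such a family, and we know of no earlier result even for $x^6+zx^2$. For infinite Jacobi matrices, irreducibility was proved by Sch\"afke in the Mathieu case (see \cite{MSW}) and by Djakov and Mityagin \cite{DM} for a class of tridiagonal pencils. Both arguments use a trace formula tied to the tridiagonal form.

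Our aim is to prove the Bender--Wu statement without any restriction on the degrees or on the coefficients. Consider on $(0,b)$ the pencil
\beq
 H(z)=-\frac{d^2}{dx^2}+V(x)+zW(x),\qquad z\in\C,
\label{pencil}
\eeq
belonging to one of the following two classes.
\begin{itemize}
\item[(A)] $b=\infty$. The functions $x^2V(x)$ and $W(x)$ are real polynomials of degrees $m+2$ and $k$, where $1\le k<m$, and the first has a positive leading coefficient.
\item[(B)] $b<\infty$. The functions $x^2(b-x)^2V(x)$ and $W(x)$ are real analytic on $[0,b]$, and $W(x)\ne W(0)$ for $0<x\le b$.
\end{itemize}
At a finite endpoint where $V$ is regular we impose any real separated boundary condition. If $V$ has a pole at $0$, we assume that $V=\ell(\ell+1)x^{-2}+O(x^{-1})$ with $\ell\ge-\frac12$ and impose the Friedrichs condition $y\sim\mathrm{const}\cdot x^{\ell+1}$. A pole at $b$ is treated in the same way.

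For real $z$ the operator $H(z)$ is self-adjoint, with simple eigenvalues
\[
 \la_0(z)<\la_1(z)<\la_2(z)<\ldots
\]
The \emph{spectral curve} $\Gamma\subset\C^2$ is the set of pairs $(\la,z)$ such that $\la$ is an eigenvalue of $H(z)$. It is an analytic curve.

\begin{theo}\label{th:main}
The spectral curve of every pencil of class {\rm(A)} or {\rm(B)} is irreducible. Consequently, for any $n$ and $n'$ there is a closed path in the $z$-plane along which $\la_n$ continues analytically to $\la_{n'}$.
\end{theo}

For even potentials on the whole line it follows that parity is the only obstruction: the spectral curve has exactly two components. The proof also gives information on the perturbation series themselves.

\begin{theo}\label{th:radius}
Let $R_n$ be the radius of convergence of the Taylor series of $\la_n(z)$ at $z=0$. There is a constant $C$, depending on the pencil, such that
\beq
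 R_n\le C(n+1)^{\frac{2(m-k)}{m+2}}\ \ \text{in class {\rm(A)}},\qquad
 R_n\le C(n+1)^2\ \ \text{in class {\rm(B)}}.
\eeq
No $\la_n(z)$ satisfies a nontrivial linear differential equation with polynomial coefficients.
\end{theo}

For the Mathieu equation $n^2$ is the true order of $R_n$ \cite{Vol}. Upper bounds for other tridiagonal pencils are given in \cite{ADM}. The last assertion of Theorem \ref{th:radius} shows that the holonomic description of finite Jacobi matrices in \cite{KS} cannot survive the passage to these infinite ones.

The main obstacle to a WKB proof is that irreducibility is an exact property, which exponentially small terms could affect. We avoid it by taking the logarithms $u$, $v$ of two cross-ratios of solutions as \emph{coordinates} on a region of $\C^2$. In these coordinates $\Gamma$ is exactly the curve $e^u(1+e^v)=1$. Asymptotic analysis is needed only to see that $u$, $v$ are coordinates on a large enough domain, and the leading order suffices for this. That is why the lower terms of $V$ and $W$ play no role. The use of such cross-ratios goes back to Sibuya \cite{Sib}; see also \cite{GMN}. The three-term equation describes a junction of three strings of eigenvalues, of the kind familiar from the spectral graphs in \cite{Shk}.

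The plan is the following. In section \ref{curve} we show that no component of $\Gamma$ carries only finitely many levels. Section \ref{paths} contains two elementary lemmas of WKB type, which are used in section \ref{cross} to construct $u$ and $v$. Both theorems are proved in section \ref{irred}. Section \ref{examples} gives examples, and section \ref{discussion} lists what remains open.

\section{Spectral curve}\label{curve}
\noindent
After a real affine change of $W$ and a rescaling of $x$ we may assume that
\begin{itemize}
\item in class (A), $V\sim x^m$ and $W\sim x^k$ as $x\to\infty$;
\item in class (B), $W>0$ on $(0,b]$ and $W\sim x^k$ as $x\to0$, which defines $k\ge1$.
\end{itemize}
Write the eigenvalue equation as
\beq
 y''=Qy,\qquad Q=V+zW-\la,
\label{ode}
\eeq
and denote the Wronskian by $[y_1,y_2]=y_1y_2'-y_1'y_2$. Let $f$ and $h$ be the solutions satisfying the boundary conditions at $0$ and at $b$, respectively. At a finite endpoint we normalise the leading coefficient of the Frobenius series to $1$. For $b=\infty$, $h$ is the decaying solution. It satisfies $h'/h\sim-\sqrt Q$ at infinity and can be chosen to depend holomorphically on $(\la,z)$ \cite{Sib,Fed}. Then $\Gamma$ is the zero set of $[f,h]$.

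At an eigenvalue, $\partial_\la[f,h]$ is a nonzero multiple of $\int f^2dx$, which does not vanish for real $z$. Hence $\Gamma$ is smooth over the real axis, and the graph of each $\la_n$ lies in exactly one irreducible component. By the min-max principle, for each $n$,
\beq
 \lim_{z\to+\infty}\frac{\la_n(z)}z=\inf W,\qquad
 \lim_{z\to-\infty}\frac{\la_n(z)}z=\sup W.
\label{slopes}
\eeq
The first limit is finite, and the second, possibly $+\infty$, is different from it.

We shall also use the bound
\beq
 |\Im\la|\le\Re\la+C(1+|z|)^m,\qquad(\la,z)\in\Gamma,
\label{sector}
\eeq
with $m=1$ in class (B). To obtain it, write $\la=\mathfrak q[y]+z\int W|y|^2dx$, where $y$ is a normalised eigenfunction and $\mathfrak q$ is the quadratic form of $H(0)$. In class (B), $W$ is bounded and $\mathfrak q$ is bounded below. In class (A), $|zW|\le\frac14x^m+C(1+|z|)^m$ and $\mathfrak q[y]\ge\frac12\int x^m|y|^2dx-C$. In both cases $|\la-\mathfrak q[y]|\le\frac12\mathfrak q[y]+C(1+|z|)^m$, and \eqref{sector} follows.

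\begin{prop}\label{pr:finite}
Every irreducible component of $\Gamma$ contains the graphs of infinitely many $\la_n$.
\end{prop}

The idea of summing the eigenvalues over a component is taken from \cite{MSW,DM}. The facts on subharmonic functions used below can be found in \cite{Ran}.

\begin{proof}
Suppose that a component $\Gamma'$ contains exactly $d$ graphs, $0\le d<\infty$. By \eqref{sector} it is not a line $z=\mathrm{const}$. We count the points of its fibres $\Gamma'_z$ with multiplicity, so that real fibres have exactly $d$ points. Fix $z_0$ and choose $\Lambda$ so that the line $\Re\la=\Lambda$ misses $\Gamma'_{z_0}$. By \eqref{sector}, for $z$ near $z_0$ the points of $\Gamma'_z$ with $\Re\la<\Lambda$ are the roots of a monic polynomial with coefficients holomorphic in $z$. Here $\Lambda$ can be arbitrarily large.

For $j\ge1$ let $s_j(z)$ be the maximum of $-\Re(\nu_1+\ldots+\nu_j)$ over all choices of $j$ points $\nu_i\in\Gamma'_z$. Put $s_j(z)=-\infty$ if there are fewer than $j$ points. By the previous paragraph $s_j$ is upper semicontinuous. Near a point where it is finite, $e^{s_j}$ is the largest modulus of a root of a monic polynomial with holomorphic coefficients. Hence $s_j$ is either subharmonic or identically $-\infty$.

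Since $s_{d+1}=-\infty$ on $\R$, which is not polar, no fibre has more than $d$ points. In particular $d\ge1$. Since $s_d$ is finite on $\R$, the closed set $E$ over which the fibre has fewer than $d$ points is polar. Off $E$ the sum $T(z)$ of the points of $\Gamma'_z$ is holomorphic, and $\Re T\ge-dC(1+|z|)^m$.

On any disc, for a large constant $C'$, the function $1/(T+C')$ is bounded and has positive real part. It therefore extends holomorphically across $E$, and by the minimum principle the extension has no zeros. So $T$ is entire, and by the Borel--Carath\'eodory inequality it is a polynomial. But by \eqref{slopes} the ratio $T(z)/z$ has a finite limit at $+\infty$ and a different limit at $-\infty$. This is impossible for a polynomial.
\end{proof}

\section{Progressive paths}\label{paths}
\noindent
In this section $Q$ depends on a large parameter $\s$ and holomorphically on further parameters. The symbols $o$ and $O$ refer to $\s\to\infty$. They are uniform in the other parameters and along the paths considered.

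A piecewise smooth path, together with a continuous root $p=\sqrt Q\ne0$ on it, is called \emph{progressive} if
\beq
 \Re(p\,dx)\ge c\,|p\,dx|\qquad\text{and}\qquad p'/p^2=o(1)
\label{progr}
\eeq
for a fixed $c\in(0,1]$. We then call $p$ the growing root along the path. A solution $y$ of \eqref{ode} \emph{follows} $p$ at a point if $y\ne0$ and $y'=(1+o(1))\,py$ there. Both notions are invariant under linear changes of $x$.

\begin{lemma}\label{le:riccati}
If $y$ follows $p$ at the initial point of a progressive path, then it follows $p$ along the whole path, and the increment of $\log y$ along the path is $(1+o(1))\int p\,dx$.
\end{lemma}

\begin{proof}
The function $w=y'/(py)-1$ satisfies
\[
 dw=-\bigl(2w+w^2+(1+w)p'/p^2\bigr)\,p\,dx .
\]
Fix $\eps\in(0,c]$. At a point where $|w|=\eps$ we have, for large $\s$,
\[
 d|w|\le\bigl(-2c\eps+\eps^2+2|p'/p^2|\bigr)|p\,dx|<0.
\]
So the inequality $|w|<\eps$ persists, and in particular $y$ has no zeros on the path. Finally $d\log y=(1+w)p\,dx$, and $\int|p\,dx|\le c^{-1}|\int p\,dx|$.
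\end{proof}

If $y_1$ follows $p$ and $y_2$ follows $-p$ at the same point, then
\beq
 [y_1,y_2]=-2p\,y_1y_2\,(1+o(1))\ne0 .
\label{wronsk}
\eeq
All our Wronskians will be evaluated in this way.

The next lemma starts a path at a finite endpoint. If $V$ is regular there, we put $\ell=0$ for the Dirichlet condition and $\ell=-1$ for the other conditions.

\begin{lemma}\label{le:end}
Let $x=\eps e^{i\alpha}\tau$, where $\eps$ is a negative power of $\s$. Suppose that
\[
 x^2Q\to\ell(\ell+1)+\omega^2\tau^2
\]
uniformly on bounded sets of complex $\tau$, with $\omega$ in a compact subset of the half-plane $\Re\omega>0$. Then there is $T=T(\s)\to\infty$, $T\le\log\s$, such that at $\tau=T$ the solution $f$ follows the root with $p\,dx=(\omega+o(1))\,d\tau$, and $\log f=O(\log\s)$. The same holds for $h$ at a finite endpoint $b$.
\end{lemma}

\begin{proof}
By the Frobenius recursion, $(\eps e^{i\alpha})^{-\ell-1}f$ converges, together with its $\tau$-derivative and locally uniformly in $\tau>0$, to a nonzero multiple of $\tau^{1/2}I_{\ell+1/2}(\omega\tau)$. As $\tau\to\infty$ this limit is $\mathrm{const}\cdot e^{\omega\tau}(1+O(1/\tau))$, and its logarithmic derivative tends to $\omega$. It remains to let $T$ grow slowly enough.
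\end{proof}

\section{Cross-ratios}\label{cross}
\noindent
We examine the equation on two length scales $\rho\ll L$, namely
\beq
 \text{(A)}\quad\rho=\s^{\frac1{2m}},\ \ L=\s^{\frac1{m-k}};\qquad\qquad
 \text{(B)}\quad\rho=\s^{-\frac1{k+3}},\ \ L=1 .
\eeq
The corresponding large parameters
\beq
 N=\s^{1/2}\rho^{1+k/2},\qquad M=\s^{1/2}L^{1+k/2}
\eeq
are positive powers of $\s$, and $N=o(M)$. Put $\phi=2\pi/(k+2)$ and introduce coordinates $(\mu,\zeta)$ in the $(\la,z)$-plane by
\beq
 z=-\s\zeta,\qquad\la=\s\zeta\rho^ke^{-i\phi}\mu .
\label{coords}
\eeq

In the inner variable $\xi$, defined by $x=\rho e^{i\phi/2}\xi$, we have
\beq
 Q\,dx^2=N^2\zeta\,\bigl(\xi^k-\mu+o(1)\bigr)\,d\xi^2
\label{inner}
\eeq
for bounded $\xi$ with $N|\xi|\to\infty$. In the outer variable $t=x/L$ we have
\beq
 Q\,dx^2=M^2\bigl(q_\zeta(t)+o(1)\bigr)\,dt^2,\qquad
 q_\zeta(t)=\begin{cases}t^m-\zeta t^k&\text{in class (A)},\\-\zeta W(t)&\text{in class (B)},\end{cases}
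\label{outer}
\eeq
for bounded $t$ away from the finite endpoints. Let $t_1=1$ in class (A) and $t_1=b$ in class (B), and put
\beq
 S=\int_0^{t_1}\!\sqrt{-q_1(t)}\,dt,\qquad c_k=\int_0^1\!\sqrt{1-\xi^k}\,d\xi,\qquad\gamma=\frac12+\frac1k .
\eeq
Put also $\kappa=\frac{m+2}{2(m-k)}$ in class (A) and $\kappa=\frac12$ in class (B).

Let $\mu_0=e^{i\phi}$ if $k\ge2$, and $\mu_0=e^{-i\pi/3}$ if $k=1$. The point $(\mu,\zeta)=(\mu_0,1)$ is real in the original coordinates: there $z=-\s$ and $\la=\pm\s\rho^k$. Both $1$ and $\mu_0$ lie in the sector
\beq
 |\arg\mu|<\min(2\phi,\,2\pi-2\phi),
\label{musector}
\eeq
and $0<|\gamma\arg\mu_0|\le\pi/2$. Choose an open interval $J$ containing $0$ and $\arg\mu_0$, whose closure satisfies \eqref{musector} and $|\gamma\arg\mu|<\pi$. Set
\beq
 \Dcal=\bigl\{(\mu,\zeta):\ \tfrac12<|\mu|<2,\ \arg\mu\in J,\ |\zeta-1|<\delta\bigr\}.
\eeq

\begin{prop}\label{pr:uv}
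If $\delta>0$ is small enough, then for all large $\s$ there are holomorphic functions $u$, $v$ on $\Dcal$ such that
\beq
 (\la,z)\in\Gamma\quad\Longleftrightarrow\quad e^u(1+e^v)=1,
\label{exact}
\eeq
and, uniformly on $\Dcal$,
\beq
 v/N\to-2ic_k\,\zeta^{1/2}\mu^\gamma,\qquad u/M\to-2iS\,\zeta^\kappa .
\label{limits}
\eeq
\end{prop}

\begin{proof}
We use finitely many paths and check the first condition in \eqref{progr} for $\zeta=1$. It then holds for $|\zeta-1|<\delta$ if $\delta$ is small. The second condition follows from Cauchy's estimate for $Q'$. This gives $p'/p^2=O(1/(N|\xi|))$ on the inner paths and $O(1/M)$ on the outer ones, except that near a finite $b$ the bound is $O(1/(M|t-b|))$. Near $x=0$ the solutions are taken on the Riemann surface of $\log x$, continued from the positive axis. At the points where we apply \eqref{wronsk} we have $\log p=O(\log\s)=o(N)$.

\smallskip
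\emph{Step 1. Three auxiliary solutions.}
For $r\rho\le|x|\le t_0L$ we have
\[
 Q=-\s\zeta x^k\bigl(1+O(r^{-k})+O(t_0)+o(1)\bigr).
\]
Fix $r$ large and $t_0$ small. On the rays $\arg x=\pm\phi/2$ the form $-x^kdx^2$ is positive. So the parts of these rays with $r\rho\le|x|\le t_0L$ are progressive in either direction, with $p'/p^2=O(1/N)$.

For $j=-1,0,1$ let $P_j$ be the point $\xi=re^{ij\phi}$. The points $P_0$ and $P_{-1}$ are the inner ends of the two segments just described, and the outer ends are
\[
 A_0=t_0Le^{i\phi/2},\qquad A_{-1}=t_0Le^{-i\phi/2}.
\]
For $j=0,-1$ let $\chi_j$ be a nonzero solution with $\chi_j'=p\chi_j$ at $A_j$, where $p$ is the root growing towards the origin. Define $\chi_1$ by the same condition at $P_1$. By Lemma \ref{le:riccati} each $\chi_j$ follows the inward growing root at $P_j$. We normalise these solutions by $\chi_j(P_j)=1$. They depend holomorphically on $(\mu,\zeta)$.

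\smallskip
\emph{Step 2. Inner Wronskians.}
On the ray $\xi=se^{ij\phi}$, $s>0$,
\[
 (\xi^k-\mu)\,d\xi^2=(s^k-\mu e^{2ij\phi})\,ds^2 .
\]
For $j=\pm1$, condition \eqref{musector} says that $\mu e^{2ij\phi}\notin[0,\infty)$. Hence the segments $[0,P_{\pm1}]$ satisfy the first condition in \eqref{progr} for the limiting form in \eqref{inner}.

In the variable $\xi^{1+k/2}$ the points $P_{-1}$, $P_0$, $P_1$ become $-a,a,-a$, where $a=r^{1+k/2}$. Join $P_{-1}$ to $P_0$ by the broken line $-a,-ia,a$ in this variable, and $P_0$ to $P_1$ by the broken line $a,ia,-a$. Both paths are progressive if $r$ is large.

We now have a closed contour $0\to P_{-1}\to P_0\to P_1\to0$. The zeros of $\xi^k-\mu$ have arguments $(\arg\mu+2\pi l)/k$, and $k\phi=2\pi-2\phi$. So by \eqref{musector} the contour encloses exactly one zero. Let $p_0=\sqrt{\xi^k-\mu}$ be continuous along the contour and close to $r^{k/2}$ at $P_0$. The growing root is $+p_0$ on $P_{-1}\to P_0$. It is $-p_0$ on $P_0\to P_1$ and on both segments $0\to P_{\pm1}$.

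Start $f$ on the segments $0\to P_{\pm1}$ by Lemma \ref{le:end}, with $\eps=\rho/N$ and $\omega^2=-\zeta\mu e^{\pm2i\phi}$. Start $\chi_{-1}$ at $P_{-1}$ and $\chi_0$ at $P_0$. Each of the four paths ends at a point $P_j$, where the solution carried along it follows the outward growing root, opposite to that of $\chi_j$. By Lemma \ref{le:riccati} and \eqref{wronsk} the corresponding four Wronskians do not vanish on $\Dcal$, and they have holomorphic logarithms
\begin{align*}
 \log[f,\chi_{\pm1}]&=-N\zeta^{1/2}\int_0^{P_{\pm1}}p_0\,d\xi+o(N),\\
 \log[\chi_{-1},\chi_0]&=+N\zeta^{1/2}\int_{P_{-1}}^{P_0}p_0\,d\xi+o(N),\\
 \log[\chi_0,\chi_1]&=-N\zeta^{1/2}\int_{P_0}^{P_1}p_0\,d\xi+o(N).
\end{align*}
Therefore
\beq
 v:=\log\frac{[f,\chi_1]\,[\chi_{-1},\chi_0]}{[f,\chi_{-1}]\,[\chi_0,\chi_1]}
 =N\zeta^{1/2}\oint p_0\,d\xi+o(N).
\label{defv}
\eeq
For $\mu>0$ the contour collapses onto the two sides of $[0,\mu^{1/k}]$, and $\oint p_0\,d\xi=-2ic_k\mu^\gamma$. This formula extends to all our $\mu$ by analyticity, which proves the first limit in \eqref{limits}.

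We need one more inner Wronskian. Since the contour encloses one zero, the initial and final values of $p_0$ at $\xi=0$ are opposite. So the growing roots on $P_{-1}\to0$ and on $0\to P_1$ agree at $0$. Move the vertex of this broken line from $0$ to a small fixed point $\xi>0$. The new path avoids the origin and is progressive. Carrying $\chi_{-1}$ along it, we find that
\beq
 [\chi_{-1},\chi_1]\ne0,\qquad\log[\chi_{-1},\chi_1]=O(N).
\label{diag}
\eeq

\smallskip
\emph{Step 3. Outer Wronskians.}
Let $\Xi(t)=\int_0^t\sqrt{-q_1}\,dt$. This function maps $(0,t_1)$ onto $(0,S)$, and we continue it into the upper half-plane. For the root $-i\Xi'$ of $q_1$, the first condition in \eqref{progr} means that $\Im\Xi$ increases with slope bounded away from zero.

Near $0$ the inverse function $t(\Xi)$ is a convergent series in $\Xi^{2/(k+2)}$. The point $\Xi_0=\Xi(t_0e^{i\phi/2})$ is small and its argument is close to $\pi/2$. In class (B), $t(\Xi)$ is also holomorphic near $(0,S]$. If $t_0$ is small, we can therefore take the path that corresponds to the straight segment from $S$ to $\Xi_0$. We straighten a short initial piece of it in the $t$-plane and start $h$ by Lemma \ref{le:end}, with $\eps=1/M$.

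In class (A), $t=1$ is a simple zero of $q_1$. An upper half-disc around it is mapped onto a neighbourhood of $S$ in the sector $-\pi/2\le\arg(\Xi-S)\le\pi$, and $(1,\infty)$ is mapped onto the half-line $S-i\R_+$. We take the path that corresponds to the broken line
\[
 S-i\infty,\quad S-i\eps_0,\quad S+\eps_0,\quad S+i\eps_0,\quad\Xi_0,
 \qquad0<\eps_0<\Im\Xi_0 .
\]
On its unbounded part $L^2Q=M^2q_\zeta(1+o(1))$ and $p'/p^2=O(1/M)$ uniformly. Since $h'/h\sim-\sqrt Q$ at infinity, Lemma \ref{le:riccati} applies to $h$. We may normalise $h=1$ at $t=2$.

In both classes $h$ arrives at $A_0$ following the root that grows away from the origin, opposite to that of $\chi_0$. Hence $[h,\chi_0]\ne0$. By \eqref{wronsk}, its logarithm is $\log h(A_0)+\log\chi_0(A_0)+o(M)$. By Lemma \ref{le:riccati} and the normalisation $\chi_0(P_0)=1$, this equals
\[
 M\int\sqrt{q_\zeta}\,dt+o(M),
\]
where a single continuous root is integrated from $t=b$ or $t=2$ along our path to $A_0$, and then along the ray to $t=0$. The mirror image of the path gives $[h,\chi_{-1}]\ne0$ and the analogous formula.

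For real $\zeta$ we deform both paths onto the real axis. The two roots coincide where $q_\zeta>0$. Where $q_\zeta<0$ they are $-i\sqrt{-q_\zeta}$ on the upper side and $+i\sqrt{-q_\zeta}$ on the lower side. The integral of $\sqrt{-q_\zeta}$ over the latter interval is $S\zeta^\kappa$. By analyticity in $\zeta$,
\[
 \log[h,\chi_{-1}]-\log[h,\chi_0]=-2iSM\zeta^\kappa+o(M).
\]
The logarithms of the inner Wronskians are $O(N)=o(M)$, so
\beq
 u:=\log\frac{[h,\chi_{-1}]\,[\chi_0,\chi_1]}{[h,\chi_0]\,[\chi_{-1},\chi_1]}
\label{defu}
\eeq
satisfies the second limit in \eqref{limits}.

\smallskip
\emph{Step 4. The equation.}
The space of solutions is two-dimensional, so we have the Pl\"ucker relations
\begin{align*}
 [f,h]\,[\chi_{-1},\chi_0]&=[f,\chi_{-1}]\,[h,\chi_0]-[f,\chi_0]\,[h,\chi_{-1}],\\
 [f,\chi_0]\,[\chi_{-1},\chi_1]&=[f,\chi_{-1}]\,[\chi_0,\chi_1]+[f,\chi_1]\,[\chi_{-1},\chi_0].
\end{align*}
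Eliminating $[f,\chi_0]$ and using \eqref{defv} and \eqref{defu}, we obtain the exact identity
\beq
 [f,h]=\frac{[f,\chi_{-1}]\,[h,\chi_0]}{[\chi_{-1},\chi_0]}\,\bigl(1-e^u(1+e^v)\bigr).
\eeq
The first factor does not vanish on $\Dcal$, and \eqref{exact} follows.
\end{proof}

\section{Irreducibility}\label{irred}
\noindent
For a ball $\Wcal\subset\Dcal$ centred at $(\mu_0,1)$, denote by $\Wcal_\s$ its image in the $(\la,z)$-plane under \eqref{coords}.

\begin{prop}\label{pr:piece}
There are a ball $\Wcal$ and a number $\s_0$ with the following property. For every $\s\ge\s_0$ the smooth part of $\Gamma$ has a connected open subset $\Gamma_\s$, lying over the disc $|z+\s|<\s/2$, such that
\begin{itemize}
\item[(i)] $\Gamma\cap\Wcal_\s$ is nonempty and is contained in $\Gamma_\s$;
\item[(ii)] the function $z$ is not injective on $\Gamma_\s$.
\end{itemize}
\end{prop}

\begin{proof}
We take $\delta<1/2$ so small that $\zeta^\kappa$ is injective for $|\zeta-1|<\delta$. By \eqref{limits} the maps $\Psi_\s=(v/N,u/M)$ converge uniformly on $\Dcal$ to
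\[
 \Psi(\mu,\zeta)=\bigl(-2ic_k\zeta^{1/2}\mu^\gamma,\ -2iS\zeta^\kappa\bigr),
\]
which is biholomorphic onto its image. Write $\Psi(\mu_0,1)=(v_0,u_0)$. Then $u_0=-2iS$ is purely imaginary, while $\Re v_0=2c_k\sin(\gamma\arg\mu_0)\ne0$.

As $\mu$ runs along the unit circle from $\mu_0$ to $1$, the first component of $\Psi(\mu,1)$ describes an arc from $v_0$ to the point $-2ic_k$ of the imaginary axis. Let $K_1$ be the $\eps$-neighbourhood of this arc, and let $K_2$ be the disc $|u-u_0|<2\eps$. Take $\eps<|\Re v_0|$ so small that the closure of $K_1\times K_2$ lies in $\Psi(\Dcal)$. Choose $\Wcal$ so that $\Psi(\overline\Wcal)$ lies in the set $|v-v_0|<\eps/2$, $|u-u_0|<\eps$.

For large $\s$ the map $\Psi_\s$ is injective on a fixed neighbourhood of $\Psi^{-1}(\overline{K_1\times K_2})$. Its inverse is defined on $K_1\times K_2$ and converges uniformly to $\Psi^{-1}$. By \eqref{exact}, this inverse identifies an open part of $\Gamma$, containing $\Gamma\cap\Wcal_\s$, with the smooth curve
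\[
 \mathcal J=\{(v,u)\in NK_1\times MK_2:\ e^u(1+e^v)=1\}.
\]
Over $v=Nv_0$ we have $\log(1+e^v)=O(N)$. So $\mathcal J$ has a point $(Nv_0,u)$ with $u/M\to u_0$, and $\Gamma\cap\Wcal_\s$ is nonempty.

The zeros of $1+e^v$ are the odd multiples of $\pi i$. Let $v_*$ be either of two consecutive zeros nearest to $-2ic_kN$. The set
\[
 \Hcal(v_*)=\bigl\{\bigl(v_*+\log(1-e^{-u}),\,u\bigr):\ u\in MK_2,\ \Re u>1\bigr\},
\]
with the principal branch of the logarithm, is a connected subset of $\mathcal J$.

Take any point $(v,u)$ of $\mathcal J$ that comes from $\Wcal_\s$. Join $v$ to $v_*+\frac1{10}$ inside $NK_1$ by a path of length $O(N)$ that keeps a distance at least $\frac1{10}$ from all zeros of $1+e^v$. Lift this path to the curve $e^u(1+e^v)=1$. Along the lift $du/dv=-e^v/(1+e^v)$ is bounded, so $u$ changes by $O(N)=o(M)$ and stays in $MK_2$. At the end of the lift $1-e^{-u}=e^{1/10}$, whence $\Re u>1$. So the endpoint belongs to $\Hcal(v_*)$.

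Thus all the points of $\Gamma\cap\Wcal_\s$, and both sets $\Hcal(v_*)$, lie in one connected component of $\mathcal J$. We take this component as $\Gamma_\s$, and (i) is proved.

On either set $\Hcal(v_*)$, the coordinate $\zeta$ is a holomorphic function of $\hat u=u/M$, which converges uniformly to $(\hat u/u_0)^{1/\kappa}$. By Rouch\'e's theorem it takes the value $(1+\eps/u_0)^{1/\kappa}$ on both sets. The two sets are disjoint, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
A connected subset of the smooth part of $\Gamma$ lies in a single irreducible component. By Proposition \ref{pr:piece}(i), the nonempty set $\Gamma\cap\Wcal_\s$ therefore singles out one component for each $\s\ge\s_0$. A point of $\Wcal_\s$ also belongs to $\Wcal_{\s'}$ for all $\s'$ near $\s$. So this component is locally constant in $\s$, hence constant. Call it $\Gamma_*$.

The centre of $\Wcal_\s$ is the real point $(\la,z)=(\pm\s\rho^k,-\s)$. Let $I=[L/3,L/2]$ in class (A) and $I=[b/3,b/2]$ in class (B). For large $\s$ we have $V-\s W\le-c\s L^k$ on $I$, with $c>0$. Test functions supported in $I$ then give
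\beq
 \la_n(-\s)\le C(n+1)^2L^{-2}-c\,\s L^k .
\label{minmax}
\eeq
Since $\rho=o(L)$, for each fixed $n$ we get $\la_n(-\s)<\pm\s\rho^k$ when $\s$ is large. At $\s=\s_0$ the opposite inequality holds for all $n\ge n_0$, with some $n_0$. By continuity, for every $n\ge n_0$ there is $\s_n>\s_0$ such that the graph of $\la_n$ passes through the centre of $\Wcal_{\s_n}$.

So $\Gamma_*$ contains the graphs of all $\la_n$ with $n\ge n_0$. Any other component would contain at most $n_0$ graphs, contrary to Proposition \ref{pr:finite}. Hence $\Gamma=\Gamma_*$.

The smooth part of an irreducible curve is connected, and it stays connected when the discrete set of critical points of $z$ is removed. This gives the statement on analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:radius}]
We first note that the graph of a function $F(z)$, holomorphic in the disc $|z+\s|<\s/2$, cannot lie in $\Gamma$ and meet $\Gamma_\s$. Indeed, $\la-F(z)$ would vanish on an open subset of the connected Riemann surface $\Gamma_\s$, hence on all of it. This contradicts Proposition \ref{pr:piece}(ii).

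For $n\ge n_0$ the graph of $\la_n$ meets $\Gamma_{\s_n}$, so $R_n\le2\s_n$. We may assume that $\rho^k\le cL^k/2$ for $\s\ge\s_0$. Then \eqref{minmax} at $\s=\s_n$ gives
\[
 \s L^{k+2}\le C'(n+1)^2 .
\]
The left-hand side equals $\s^{(m+2)/(m-k)}$ in class (A) and $\s$ in class (B), which yields the stated bounds. For $n<n_0$ the radius $R_n$ is finite, since the graph of an entire $\la_n$ would be a proper component of $\Gamma$.

Suppose that some $\la_n$ satisfies a linear differential equation with polynomial coefficients. By Theorem \ref{th:main}, so does every local branch $\la(z)$ of $\Gamma$. For large $\s$ the disc $|z+\s|<\s/2$ contains no singular point of the equation. A local branch of $\Gamma_\s$ then extends holomorphically to this disc, which we have just seen to be impossible.
\end{proof}

\section{Examples}\label{examples}
\noindent
The following three families show the scope of the theorems.

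\smallskip
{\bf 6.1} {\em Even anharmonic oscillators.}
Let $V$ and $W$ be even real polynomials, with $V$ confining and $\deg V>\deg W\ge2$, and consider \eqref{pencil} on the whole line. The even and odd eigenfunctions solve the Neumann and Dirichlet problems on the half-line, both of class (A). So the spectral curve has exactly two irreducible components. One carries $\la_0,\la_2,\ldots$ and the other carries $\la_1,\la_3,\ldots$

A rescaling of $x$ turns the oscillator $-d^2/dx^2+x^2+gx^{2j}$, $j\ge2$, into
\[
 g^{\frac1{j+1}}\Bigl(-\frac{d^2}{dx^2}+x^{2j}+zx^2\Bigr),\qquad z=g^{-\frac2{j+1}} .
\]
For $j=2$ we recover the irreducibility theorem of \cite{EG1}. The sextic, the octic and all higher oscillators behave in the same way. Their strong coupling series in $z$ have radii of convergence $O\bigl(n^{2(j-1)/(j+1)}\bigr)$.

\smallskip
{\bf 6.2} {\em Radial oscillators.}
Consider $-\Delta+V(|x|)+zW(|x|)$ in $\R^D$, $D\ge2$, with real polynomials $V$, $W$ such that $V$ is confining and $\deg V>\deg W\ge1$. The states of angular momentum $l$ solve a problem of class (A) with $\ell=l+(D-3)/2\ge-\frac12$. Hence all the levels with a given $l$ are branches of one analytic function.

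\smallskip
{\bf 6.3} {\em Infinite Jacobi matrices.}
Let $\alpha,\beta\in\{-\frac12\}\cup[0,\infty)$. On $(0,\pi)$ take
\[
 V=\frac{\alpha^2-\frac14}{4\sin^2\frac x2}+\frac{\beta^2-\frac14}{4\cos^2\frac x2},\qquad W=\cos x .
\]
At an endpoint whose parameter is $\frac12$ or $-\frac12$ we impose the Dirichlet or the Neumann condition, respectively. This pencil is of class (B). In the basis of eigenfunctions of $H(0)$ it is the tridiagonal matrix
\beq
 \operatorname{diag}\Bigl(\bigl(n+\tfrac{\alpha+\beta+1}2\bigr)^2\Bigr)_{n\ge0}+zB,
\label{jac}
\eeq
where $B$ is the recurrence matrix of the orthonormal Jacobi polynomials with parameters $\alpha,\beta$.

The values $\alpha,\beta=\pm\frac12$ give the four Mathieu problems, for which we recover Sch\"afke's theorem. The values $\beta=\pm\frac12$ with integer $\alpha$ give the two parity classes of the spheroidal equation. Integer $\alpha=\beta$ gives the rigid rotator in an electric field.

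For $\alpha=\beta$ the matrix $B$ has zero diagonal. Each Taylor coefficient of $\la_n(z)$ then coincides with that of a large enough finite section of \eqref{jac}, and so is given by the formulae of \cite{KS}. By our theorems the resulting series has radius of convergence $O(n^2)$ and is not holonomic, and its analytic continuation produces the whole spectrum.

\section{Discussion}\label{discussion}
\noindent
Some hypothesis on $W$ is necessary in class (B). If the whole problem is symmetric about the midpoint of the interval, the curve splits by parity. In class (A) no such hypothesis is needed, because the inner scale $\rho$ can be taken so large that only the leading term of $W$ is visible.

Three questions are not settled here. First, we have shown that the monodromy acts transitively on the levels, but we have not determined the monodromy group. It is natural to expect all permutations of finite support. Second, for potentials on the whole line that are not even, the left endpoint is replaced by a second turning region, and the three-term equation \eqref{exact} may acquire further terms. Third, the tridiagonal pencils with off-diagonal entries $n^\alpha$ studied in \cite{DM,ADM} do not in general come from a second order differential equation. To treat them by the present method one would need a version of Proposition \ref{pr:uv} for difference equations.

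\begin{thebibliography}{99}

\bibitem{ADM} J. Adduci, P. Djakov and B. Mityagin, \emph{Convergence radii for eigenvalues of tri-diagonal matrices}, Lett. Math. Phys. {\bf91} (2010), 45--60; arXiv:0901.4031.

\bibitem{Al} P. Alexandersson, \emph{On eigenvalues of the Schr\"odinger operator with an even complex-valued polynomial potential}, Comput. Methods Funct. Theory {\bf12} (2012), 465--481.

\bibitem{AG} P. Alexandersson and A. Gabrielov, \emph{On eigenvalues of the Schr\"odinger operator with a complex-valued polynomial potential}, Comput. Methods Funct. Theory {\bf12} (2012), 119--144.

\bibitem{BW} C. M. Bender and T. T. Wu, \emph{Anharmonic oscillator}, Phys. Rev. {\bf184} (1969), 1231--1260.

\bibitem{DM} P. Djakov and B. Mityagin, \emph{Trace formula and spectral Riemann surfaces for a class of tri-diagonal matrices}, J. Approx. Theory {\bf139} (2006), 293--326; arXiv:math-ph/0509030.

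\bibitem{EG1} A. Eremenko and A. Gabrielov, \emph{Analytic continuation of eigenvalues of a quartic oscillator}, Comm. Math. Phys. {\bf287} (2009), 431--457.

\bibitem{EG2} A. Eremenko and A. Gabrielov, \emph{Irreducibility of some spectral determinants}, arXiv:0904.1714.

\bibitem{Fed} M. V. Fedoryuk, \emph{Asymptotic Analysis: Linear Ordinary Differential Equations}, Springer, Berlin, 1993.

\bibitem{GMN} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. {\bf234} (2013), 239--403.

\bibitem{KS} V. B. Kuznetsov and E. K. Sklyanin, \emph{Eigenproblem for Jacobi matrices: hypergeometric series solution}, arXiv:math/0509298.

\bibitem{MSW} J. Meixner, F. W. Sch\"afke and G. Wolf, \emph{Mathieu Functions and Spheroidal Functions and Their Mathematical Foundations}, Lecture Notes in Math. {\bf837}, Springer, Berlin, 1980.

\bibitem{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

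\bibitem{Shk} A. A. Shkalikov, \emph{Spectral portraits of the Orr--Sommerfeld operator with large Reynolds numbers}, J. Math. Sci. {\bf124} (2004), 5417--5441.

\bibitem{Sib} Y. Sibuya, \emph{Global Theory of a Second Order Linear Ordinary Differential Equation with a Polynomial Coefficient}, North-Holland, Amsterdam, 1975.

\bibitem{Sim} B. Simon, \emph{Coupling constant analyticity for the anharmonic oscillator}, Ann. Physics {\bf58} (1970), 76--136.

\bibitem{Vol} H. Volkmer, \emph{Quadratic growth of convergence radii for eigenvalues of two-parameter Sturm--Liouville equations}, J. Differential Equations {\bf128} (1996), 327--345.

\end{thebibliography}
\end{document}
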